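\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Hn}{\mathbb H^n}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathbb W}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\Reg}{\mathcal R}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\df}{\mathfrak d}
\newcommand{\Haus}{\mathscr H}
\newcommand{\nH}{\nabla_{\!H}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}

\begin{document}

\title[Euclidean regularity of perimeter minimizers]
{Euclidean regularity of perimeter minimizers\\ in the Heisenberg group}
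\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ minimize the horizontal perimeter in the Heisenberg group $\Hn$, $n\geq2$. We prove that, outside a closed set of codimension at least four, $\p E$ is a hypersurface of class $C^{1,1}$ in the Euclidean sense, smooth away from its characteristic points. In $\mathbb H^2$ the exceptional set has locally finite length. The proof rests on an $\e$-regularity theorem at characteristic points, obtained by comparing $E$ with its vertical translates.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the regularity of sets minimizing the $H$-perimeter in the Heisenberg group $\Hn$, $n\geq 2$. With no a priori assumption, we show that their boundary is a Euclidean $C^{1,1}$ hypersurface outside a closed set of codimension four, see Theorem \ref{main}.

Several steps of De Giorgi's regularity scheme are available in $\Hn$: the Lipschitz approximation \cite{M1,MS}, the height estimate of Monti and Vittone \cite{MV}, and the harmonic approximation \cite{M2,Y}. Such a scheme only sees points where the boundary is close to a vertical hyperplane. It misses the \emph{characteristic points}, where the tangent plane is horizontal. These occur in the simplest minimizers, and they can fill an $n$-dimensional submanifold. Other results start from a graph. Euclidean Lipschitz intrinsic graphs that are vanishing viscosity solutions are smooth \cite{CCM}. For graphs in the vertical direction, the characteristic set and the Dirichlet problem are studied in \cite{CHMY,CHY}, local boundedness is proved in \cite{SCV}, and Lipschitz continuity under the bounded slope condition in \cite{PSTV}.

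Our main technical result is an $\e$-regularity theorem that applies at characteristic points, see Theorem \ref{char}. It says that a minimizer close to a graph in the vertical direction is itself such a graph, of class $C^{1,1}$. We then show that this situation, or the flat one, occurs at all points outside a set of codimension four.

We write $\Hn=\mathbb C^n\times\R$, with the product
\[
(z,t)\ast(\zeta,\tau)=\Big(z+\zeta,\ t+\tau+2\,\mathrm{Im}\sum_jz_j\bar\zeta_j\Big).
\]
The vector fields $X_j=\p_{x_j}+2y_j\p_t$ and $Y_j=\p_{y_j}-2x_j\p_t$, where $z_j=x_j+iy_j$, form an orthonormal frame of the horizontal bundle $H$. The horizontal gradient is $\nH$. The dilations are $\delta_r(z,t)=(rz,r^2t)$. Balls $B_r(p)$, Hausdorff measures $\Haus^d$ and Hausdorff dimension refer to the left-invariant distance given by the norm $\|(z,t)\|=(|z|^4+t^2)^{1/4}$. We let $B_r=B_r(0)$, and $|A|$ is the Lebesgue measure of $A$. Hypersurfaces have dimension
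\[
m=2n+1 .
\]
The total variation of the distributional horizontal gradient of a function $g$ is $|D_Hg|$. For a set $E$, the measure $\mu_E=|D_H\chi_E|$ is the \emph{$H$-perimeter}. When it is locally finite, the \emph{outer} unit normal $\nu_E$ is defined by $\int_E\dive\varphi=\int\langle\varphi,\nu_E\rangle\,d\mu_E$ for horizontal test fields $\varphi$.

\begin{definition}
A set $E$ with locally finite $H$-perimeter in an open set $\Omega\subset\Hn$ is a \emph{minimizer} in $\Omega$ if $\mu_E(U)\leq\mu_F(U)$ whenever $U$ is open and $E\Delta F\Subset U\Subset\Omega$. It is \emph{entire} if $\Omega=\Hn$.
\end{definition}

We identify a minimizer $E$ with the open set of points having a neighbourhood almost contained in $E$. Then $\p E=\spt\mu_E$ in $\Omega$. Convergence of sets is meant in $L^1_{\mathrm{loc}}$. A point $p$ of a $C^1$ hypersurface $S$ is \emph{characteristic} if $T_pS=H_p$. We denote by $\Reg(E)$ the set of points near which $\p E$ is a $C^\infty$ hypersurface without characteristic points.

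\begin{theorem}[Euclidean regularity]\label{main}
Let $n\geq2$ and let $E$ be a minimizer in $\Omega\subset\Hn$. There is a relatively closed set $\Sigma\subset\p E\cap\Omega$ such that:
\begin{itemize}
\item[i)] $(\p E\cap\Omega)\setminus\Sigma$ is an embedded hypersurface of class $C^{1,1}$ in $\R^{2n+1}$, and it is of class $C^\infty$ near each of its non-characteristic points;
\item[ii)] $\Sigma$ has Hausdorff dimension at most $m-4=2n-3$;
\item[iii)] if $n=2$ or $n=3$, then $\Haus^{2n-3}(\Sigma\cap K)<\infty$ for every compact $K\subset\Omega$.
\end{itemize}
\end{theorem}

Thus in $\mathbb H^2$, where $\p E$ has dimension $5$, the set $\Sigma$ has locally finite length. By contrast, the characteristic set of the minimizer $\{t<2\sum x_jy_j\}$ has dimension $n$. The theorem fails for $n=1$, because of the examples in \cite{R}. For $n\geq4$, the cylinder over the Simons cone gives a set $\Sigma$ of dimension $2n-6$. We do not know the optimal bound in ii), nor whether $\Sigma$ is empty for $n=2,3$.

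The proof uses two $\e$-regularity theorems. To state the first, let $\W=\{x_1=0\}$, with points $w=(y_1,z',t)\in\R\times\mathbb H^{n-1}$, and write $(w,x)$ for the point $w\ast(x\mathrm e_1)$. We set
\[
D_r=\{w\in\W:|y_1|<r,\ \|(z',t)\|<r\},\qquad E_{p,r}=\delta_{1/r}(p^{-1}\ast E),
\]
and $E_r=E_{0,r}$. \emph{Blow-ups} of $E$ at $p$ are limits of $E_{p,r_j}$ with $r_j\to0$. The flatness of $E$ is
\[
\beta(E,p,r)=\min_\Pi|(E_{p,r}\Delta\Pi)\cap B_1|,
\]
where $\Pi$ ranges over the vertical half-spaces $\{(z,t):z\cdot e<0\}$, $e\in\R^{2n}\setminus\{0\}$.

\begin{theorem}[Flat points]\label{flat}
Let $n\geq2$. There are positive constants $\beta_0,r_0$ and $C_k$, $k\in\mathbb N$, depending only on $n$ and $k$, with the following property. Let $E$ be a minimizer in $B_1$ with $0\in\p E$ and $\beta(E,0,1)\leq\beta_0$. Then, after a unitary rotation, $E$ coincides in $D_{r_0}\times(-r_0,r_0)$ with $\{x<\phi(w)\}$, where $\phi\in C^\infty(D_{r_0})$ and $\|\phi\|_{C^k}\leq C_k$ for all $k$.
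\end{theorem}

This is our point of departure. We know of no published proof, so we give one in Section \ref{two}. It combines the slicing method of \cite{MV} with De Giorgi's oscillation argument and with improvement of flatness in the form due to Savin \cite{Sa}.

For the second theorem, let $\tau_s(z,t)=(z,t+s)$ and $E^s=\tau_{-s}(E)$. A set $F$ is \emph{decreasing} if $F^s\subset F$ for all $s>0$. It is \emph{monotone} if $F$ or its complement is decreasing, and \emph{vertical} if $F^s=F$ for all $s$.

\begin{theorem}[Characteristic points]\label{char}
Let $n\geq2$. Let $E_j$ be minimizers in $B_{R_j}$, with $R_j\to\infty$ and $0\in\p E_j$. Assume that $E_j\to F$, where $F$ is monotone and not vertical. Then there is a neighbourhood $U$ of $0$ such that, for large $j$, the set $\p E_j\cap U$ is a graph $t=u_j(z)$ with $u_j$ bounded in $C^{1,1}$. All its non-characteristic points belong to $\Reg(E_j)$.
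\end{theorem}

Theorems \ref{char} and \ref{main} are proved in Section \ref{four}, after the study of vertical translations in Section \ref{three}. The number four arises as follows. A vertical translation by $s$ can be cut off by a contact flow, at a cost of order $s^2$ in perimeter. In a ball of radius $r=\sqrt s$ where $E$ is far from monotone, the union and the intersection of $E$ and $E^s$ can be improved by an amount of order $r^m$. Hence there are at most $Cr^{4-m}$ disjoint such balls.

The comparison with translates is borrowed from the theory of nonlocal minimal surfaces \cite{SV,CSV}, and contact flows are used as variations in \cite{M2}. The passage from approximate to exact monotonicity is in the spirit of \cite{Ca}, although our argument is variational. For $n\geq4$ we also use the growth of positive Jacobi fields on minimizing cones, as in \cite{Si3,CMS}; this is adapted to $\Hn$ in Appendix B. The known facts (A1)--(A5) that we quote are stated in Appendix A. From now on $n\geq2$.

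\section{Regularity at flat points}\label{two}

\subsection{Intrinsic graphs}

In the coordinates $(w,x)$, Lebesgue measure is unchanged, $X_1=\p_x$, and $Y_1=\p_{y_1}-4x\p_t$. The other horizontal fields form the horizontal gradient $\nabla'$ of $\mathbb H^{n-1}$. For a smooth function $\phi(w)$ let
\[
\nabla^\phi=(\p_{y_1}-4\phi\,\p_t,\nabla'),\qquad
\M[\phi]=\nabla^\phi\cdot\frac{\nabla^\phi\phi}{\sqrt{1+|\nabla^\phi\phi|^2}} .
\]
Since $n\geq2$, the fields $\nabla^\phi$ satisfy H\"ormander's condition. The linearization of $\M$ at $0$ is $\Delta_\W=\p_{y_1}^2+\nabla'\cdot\nabla'$. We associate with $\phi$ the function $f=x-\phi(w)$ and the field $N=\nH f/|\nH f|$. On $\{f=c\}$ we have $\dive N=-\M[\phi+c]$.

Let $E$ be a minimizer in $\Omega$. By the coarea formula, $\chi_E$ also minimizes $|D_H\cdot|$ among functions. Let $g\geq0$ be Lipschitz, with $\spt g\cap\overline E$ compact in $\Omega$. Comparing $\chi_E$ with $(1-\sigma g)\chi_E$ for small $\sigma>0$ gives $\int g\,d\mu_E\leq\int_E|\nH g|$. Subtracting the Gauss--Green formula for $gN$, we obtain
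\begin{equation}\label{cal}
\frac12\int g\,|\nu_E-N|^2d\mu_E\leq\int_E\big(|\nH g|-\langle\nH g,N\rangle-g\dive N\big).
\end{equation}

\begin{lemma}\label{touch}
Let $E$ be a minimizer and $\phi$ a smooth function. If $E\subset\{x<\phi\}$ near a point $(w_0,\phi(w_0))\in\p E$, then $\M[\phi](w_0)\geq0$. If instead $E\supset\{x<\phi\}$ near this point, then $\M[\phi](w_0)\leq0$.
\end{lemma}

\begin{proof}
In the first case, add $|w-w_0|^4$ to $\phi$ and use $g=(f+\sigma)_+$ in \eqref{cal}, with $\sigma>0$ small. If $\M[\phi](w_0)<0$, the right hand side is negative, which is impossible. The second case is symmetric.
\end{proof}

\begin{lemma}\label{sob}
Let $|\phi|+|\p_t\phi|\leq1$ on $D_1$, and let $g$ be a function such that $\nabla^\phi g$ is a finite measure on $D_1$. Then
\[
\inf_{c\in\R}\int_{D_{1/2}}|g-c|\leq C|\nabla^\phi g|(D_{1/2}).
\]
If $g$ has compact support in $D_1$, then $\|g\|_{L^{m/(m-1)}}\leq C|\nabla^\phi g|(D_1)$.
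\end{lemma}

\begin{proof}
By approximation \cite{FSSC1}, we may take $g$ smooth. Let $B=\p_{y_1}-4\phi\p_t$. On each leaf $\{y_1=\mathrm{const}\}$ we use the Poincar\'e and Sobolev inequalities of $\mathbb H^{n-1}$, see \cite{GN,MM}.

Fix a test function $\eta(z',t)$ with integral $1$, supported in the ball of radius $1/2$, and let $\bar g(y_1)=\int g\eta\,dz'dt$. Then
\[
\bar g'=\int\eta\,Bg\,dz'dt-4\int(g-\bar g)\,\p_t(\phi\eta)\,dz'dt .
\]
So both $\|g-\bar g\|_{L^1(D_{1/2})}$ and $\int_{-1/2}^{1/2}|\bar g'|$ are at most $C\int_{D_{1/2}}|\nabla^\phi g|$. This proves the first inequality.

Now let $g$ have compact support, and let $I=\int|\nabla^\phi g|$. Taking norms on the leaves, we have $\int\|g\|_{2n/(2n-1)}dy_1\leq CI$. Moreover
\[
\frac d{dy_1}\|g\|_1=\int\big(B|g|-4|g|\p_t\phi\big)dz'dt,
\]
so $\sup_{y_1}\|g\|_1\leq CI$. By H\"older's inequality,
\[
\int|g|^{1+1/2n}\leq\int\|g\|_1^{1/2n}\|g\|_{2n/(2n-1)}dy_1\leq CI^{1+1/2n}.\qedhere
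\]
\end{proof}

\subsection{Decay of the oscillation}

Let $Z_R=D_R\times(-1,1)$. We say that $E$ is \emph{$\e$-close to $\phi$ over $D_R$} if $\{x<\phi-\e\}\subset E\subset\{x<\phi+\e\}$ in $Z_R$.

\begin{lemma}\label{osc}
There is $\gamma=\gamma(n)\in(0,1)$ with the following property. Let $E$ be a minimizer in $Z_1$ that is $\e$-close to $\phi$ over $D_1$. Assume that $\e+\|\phi\|_{C^1}\leq\gamma$ and that $|\dive N|\leq\gamma\e$ on $\{|f|\leq3\e\}$. Then $E$ is $(1-\gamma)\e$-close over $D_{1/4}$ to one of the functions $\phi\pm\gamma\e$.
\end{lemma}

\begin{proof}
{\em Step 1.} In the first two steps we only assume that $E\cap Z_1\subset\{f<\e\}$, that $|\dive N|\leq\e$ on $\{0\leq f\leq\e\}$, and that $\e$ and $\|\phi\|_{C^1}$ are small. In particular $\langle N,X_1\rangle\geq3/4$.

Let $S_\la=\{w:(w,\phi(w)+\la\e)\in E\}$. Let $a(\la,R)$ be the measure of $S_\la\cap D_R$, and let $b(\la,R)=|\nabla^{\phi+\la\e}\chi_{S_\la}|(D_R)$. With $U(\la,R)=Z_R\cap\{f>\la\e\}$, set
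\begin{gather*}
A(\la,R)=\mu_E(U(\la,R)),\qquad V(\la,R)=\int_\la^1a(\sigma,R)\,d\sigma,\\
e(\la,R)=\frac1{\e^2}\int_{U(\la,R)}|\nu_E-N|^2d\mu_E .
\end{gather*}
Integration along the lines of $X_1$ gives, for a.e.~$\la$,
\begin{equation}\label{flux}
a(\la,R)=\int_{U(\la,R)}\langle\nu_E,X_1\rangle\,d\mu_E .
\end{equation}
The fields $W-(Wf)X_1$, for $W\in\{X_2,\dots,X_n,Y_1,\dots,Y_n\}$, are horizontal and orthogonal to $N$. Hence the derivatives of $\chi_E$ along them are bounded by $C|\nu_E-N|\mu_E$. On $\{f=\la\e\}$ they act as the fields $\nabla^{\phi+\la\e}$. By Fubini's theorem in the coordinates $(w,f)$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{slice}
\int_k^lb(\la,R)\,d\la\leq C\,e(k,R)^{1/2}\big(A(k,R)-A(l,R)\big)^{1/2}.
\end{equation}

We claim that, for $0\leq k<l\leq1$ and $R+h<1$,
\begin{equation}\label{cacc}
A(l,R)+e(l,R)\leq\frac{C}{(l-k)h^2}\,V(k,R+h).
\end{equation}
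Take a cut-off function $\zeta\in C^\infty_c(D_{R+h})$ with $\zeta=1$ on $D_R$ and $|\nabla\zeta|\leq C/h$. Use $g=(f/\e-k-2(1-\zeta))_+$ in \eqref{cal}. The integrand on the right is at most $C\e h^{-2}$, and $|E\cap\{g>0\}|\leq\e V(k,R+h)$. This bounds $e((k+l)/2,R)$ as claimed. Next, $1\leq2\langle\nu_E,X_1\rangle+C|\nu_E-N|^2$, so \eqref{flux} gives $A\leq2a+C\e^2e$ for a.e.~$\la$. Averaging over $\la\in((k+l)/2,l)$ proves \eqref{cacc}.

{\em Step 2.} There is $\sigma_0(n)>0$ such that $V(0,1/2)\leq\sigma_0$ implies $E\cap Z_{1/4}\subset\{f<\e/2\}$.

Let $k_j=\frac12-2^{-j-1}$, $R_j=\frac14+2^{-j-2}$, $R_j'=(R_j+R_{j+1})/2$, and $V_j=V(k_j,R_j)$. For a.e.~$\la>k_{j+1}$, \eqref{flux} and \eqref{cacc} give $a(\la,R_{j+1})\leq C^{j+1}V_j$. Lemma \ref{sob}, applied to $\chi_{S_\la}$ times a cut-off function, gives
\[
a(\la,R_{j+1})^{1-1/m}\leq C^{j+1}\big(b(\la,R_j')+a(\la,R_j')\big).
\]
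By \eqref{slice} and \eqref{cacc}, the integral of the right hand side over $(k_{j+1},1)$ is at most $C^{j+1}V_j$. Therefore $V_{j+1}\leq C^{j+1}V_j^{1+1/m}$, and $V_j\to0$ if $V_0$ is small.

{\em Step 3.} We return to the assumptions of the lemma and omit the argument $R=1/2$. Adding a constant to $\phi$ does not change $N$. Applying \eqref{cacc} to the pair $(\phi-3\e,4\e)$ in place of $(\phi,\e)$, we get $A(-2)+e(-2)\leq C$. Since $-\langle\nu_E,X_1\rangle\leq C|\nu_E-N|^2$, \eqref{flux} yields
\begin{equation}\label{mono}
a(\la)\leq a(\la')+C\e^2\qquad\text{for a.e.~}\la'<\la .
\end{equation}
So either $a(\la)\leq\frac34|D_{1/2}|$ for a.e.~$\la>0$, or $a(\la)\geq\frac14|D_{1/2}|$ for a.e.~$\la<0$. The two cases are exchanged by passing to the complement and to $-f$. Assume the first. Then $a(\la)\leq Cb(\la)$ for a.e.~$\la>0$, by Lemma \ref{sob}.

Let $l_i=1-2^{-i}$, let $I$ be a large integer, and let $\gamma\leq2^{-I-3}$. For $1\leq i\leq I$, inequality \eqref{cacc} for the pair $(\phi+l_{i-1}\e,2^{1-i}\e)$ gives $e(l_i)\leq C4^{-i}$. For one such $i$ we have $A(l_i)-A(l_{i+1})\leq C/I$. By \eqref{slice}, the mean of $a$ over $(l_i,l_{i+1})$ is then at most $CI^{-1/2}$. By \eqref{mono}, $a(\la)\leq CI^{-1/2}+C\e^2\leq\sigma_0$ for a.e.~$\la>l_{i+1}$, if $I$ is large and $\gamma$ is small. Step 2 for the pair $(\phi+l_{i+1}\e,2^{-i-1}\e)$ shows that $E\cap Z_{1/4}\subset\{f<(1-2\gamma)\e\}$.
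\end{proof}

\begin{lemma}\label{harm}
Let $E_j$ be minimizers in $Z_1$ that are $\e_j$-close to $\phi_j$ over $D_1$. Assume that $\e_j\to0$, $\|\phi_j\|_{C^2}\to0$, and $\sup|\M[\phi_j]|=o(\e_j)$. Then a subsequence of the sets
\[
\big\{\big(w,(x-\phi_j(w))/\e_j\big):(w,x)\in\p E_j\cap Z_{1/2}\big\}
\]
converges in the Hausdorff distance to the graph of a smooth function $v$ with $|v|\leq1$ and $\Delta_\W v=0$.
\end{lemma}

\begin{proof}
Let $N_j$ be the field associated with $\phi_j$. It has divergence $o(\e_j)$ on $\{|x-\phi_j|\leq C\e_j\}$. Fix $w_0\in D_{1/2}$, translate $(w_0,\phi_j(w_0))$ to the origin, and dilate by $1/r$. This map has the form $(w,x)\mapsto(\Lambda w,(x-\phi_j(w_0))/r)$ with $\Lambda$ affine. For fixed $r$, it preserves the asymptotic assumptions.

Hence, for each $i$ and all large $j$, Lemma \ref{osc} can be applied successively at the scales $r=c,c/4,\dots,c4^{-i}$, uniformly in $w_0$. Over the Euclidean ball of centre $w_0$ and radius $c'16^{-i}$, the oscillation of $(x-\phi_j)/\e_j$ on $\p E_j$ is therefore at most $2(1-\gamma)^i$. Every line of $X_1$ meets $\p E_j$. The Arzel\`a--Ascoli argument gives a continuous limit $v$.

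If a smooth $\psi$ touches $v$ strictly from above at $w_0$, then $\phi_j+\e_j(\psi+c_j)$, with $c_j\to0$, touches $E_j$ from above over points $w_j\to w_0$. By Lemma \ref{touch},
\[
0\leq\M[\phi_j+\e_j(\psi+c_j)](w_j)=\e_j\big(\Delta_\W\psi(w_0)+o(1)\big).
\]
The same holds from below, so $v$ is a viscosity solution. The Dirichlet problem for $\Delta_\W$ has solutions $h$, smooth in the interior, on a basis of domains \cite{Bo}. Comparison with $h\pm\sigma y_1^2$, $\sigma\to0$, shows that $v=h$ there.
\end{proof}

\subsection{Proof of Theorem \ref{flat}}

In the degree of a polynomial on $\W$, the variable $t$ counts twice. Let $\mathcal P_k$ be the space of polynomials of degree at most $k$ that vanish at $0$, and let $|P|$ be the largest modulus of a coefficient of $P$.

\begin{lemma}\label{taylor}
For each $k\geq1$ there are $\e_k,C_k>0$ with the following property. Let $E$ be a minimizer in $Z_1$, with $0\in\p E$, that is $\e$-close to $0$ over $D_1$ for some $\e\leq\e_k$. Then there is $P\in\mathcal P_k$ with $|P|\leq C_k\e$ such that $E$ is $C_k\e r^{k+1/2}$-close to $P$ over $D_r$ for all $r\leq1$.
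\end{lemma}

\begin{proof}
Let $J$ denote the Taylor polynomial of degree $k-2$ at $0$, with $J=0$ if $k=1$. Let $\mathcal A=\{P\in\mathcal P_k:J\M[P]=0\}$. The operator $\Delta_\W$ maps $\mathcal P_k$ onto the polynomials of degree at most $k-2$, as one sees by expanding in powers of $y_1$. So $\mathcal A$ is a manifold near $0$, and its tangent space at $0$ is $\mathcal P_k\cap\ker\Delta_\W$. It is invariant under $P\mapsto P^r=r^{-1}P\circ\delta_r$, because $\M[P^r]=r\M[P]\circ\delta_r$. For $P\in\mathcal A$ we have $\M[P]=(\mathrm{id}-J)(\M[P]-\Delta_\W P)$. Hence
\begin{equation}\label{approx}
|\M[P^r]|\leq C|P|^2r^k\quad\text{on }D_1,\qquad\text{if }|P|\leq1,\ r\leq1 .
\end{equation}

We claim that there are $\vartheta,\sigma,C>0$ for which the following holds. Suppose that $0\in\p E$ and that $E$ is $\e$-close to $P\in\mathcal A$ over $D_1$, with $\e+|P|\leq\sigma$ and $|\M[P]|\leq\sigma\e$. Then $E$ is $\e\vartheta^{k+1/2}$-close over $D_\vartheta$ to some $P'\in\mathcal A$ with $|P'-P|\leq C\e$.

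Indeed, along a sequence with $\sigma\to0$, Lemma \ref{harm} gives a function $v$ with $v(0)=0$. By hypoellipticity, its Taylor polynomial $v_k$ of degree $k$ satisfies $|v_k|\leq C$, and $|v-v_k|\leq C\vartheta^{k+1}$ on $D_\vartheta$. Fix $\vartheta$ so that $C\vartheta^{1/2}\leq1/2$. Since $\Delta_\W v_k=0$, there are $P_j'=P_j+\e_jv_k+o(\e_j)$ in $\mathcal A$. These polynomials work for large $j$, and the claim follows.

Start from $P_0=0$. Suppose that $E$ is $\e r^{k+1/2}$-close to $P_i\in\mathcal A$ over $D_r$, where $r=\vartheta^i$ and $|P_i|\leq C'\e$. If $\e_k$ is small, \eqref{approx} lets us apply the claim to $E_r$, $P_i^r$ and $\e r^{k-1/2}$. We obtain $P_{i+1}$, whose coefficients of degree $l$ differ from those of $P_i$ by at most $C\e r^{k+1/2-l}$. These increments are summable, which fixes $C'$ and closes the induction. The polynomial $P=\lim P_i$ has the required properties.
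\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
Fix a small $\e>0$. If $\beta_0$ is small, by (A1) we can rotate so that $E_{q,c}$ is $\e$-close to $0$ over $D_1$ for all $q\in\p E\cap B_c$, where $c=c(n)$. By Lemma \ref{taylor} with $k=1$, we have $|x_1(q^{-1}\ast q')|\leq C\e\|q^{-1}\ast q'\|$ for $q,q'\in\p E$ near $0$. So $E$ is, in a fixed neighbourhood of $0$, the subgraph of a function $\phi$. Moreover, its points $q=(w,\phi(w))$ and $q'=(w',\phi(w'))$ satisfy
\begin{equation}\label{half}
\|q^{-1}\ast q'\|\leq C|w-w'|^{1/2}.
\end{equation}

The case $k=1$ also shows that, after a further rotation $C\e$-close to the identity, $E_{q,r}$ is $Cr^{1/2}$-close to $0$ over $D_1$. For each $k$ we can therefore apply Lemma \ref{taylor} at a scale depending only on $n$ and $k$. In the original coordinates, we get a polynomial $G_q$ on $\Hn$ with coefficients bounded in terms of $n$ and $k$, such that $X_1G_q(q)\geq1/2$ and
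\[
|G_q(q')|\leq C_k\|q^{-1}\ast q'\|^{k+1/2}\qquad\text{for }q'\in\p E\text{ near }q .
\]
Near $q$, the set $\{G_q=0\}$ is the graph of a function $\psi_q$ with uniformly bounded derivatives. By \eqref{half}, $|\phi(w')-\psi_q(w')|\leq C_k|w'-w|^{k/2}$. Campanato's characterization of H\"older spaces now bounds all the Euclidean derivatives of $\phi$.
\end{proof}

We record two consequences. By (A3), $\Reg(E)$ contains $\Haus^m$-almost all of $\p E$, and in particular it is dense in $\p E$. If minimizers $E_j$ converge to $F$, then $\p E_j\to\p F$ smoothly near each point of $\Reg(F)$.

\subsection{Jacobi fields and the maximum principle}

Near a point of $\Reg(E)$, up to a rotation, we have $E=\{x<\phi\}$ with $\M[\phi]=0$. Let $\mathcal L_\phi$ be the linearization of $\M$ at $\phi$. A function $\xi$ on $\Reg(E)$ is a \emph{Jacobi field} if $\mathcal L_\phi\big(\xi\sqrt{1+|\nabla^\phi\phi|^2}\big)=0$ in these charts. This means that the mean curvature is stationary when $\p E$ moves with velocity $\xi\nu_E$. Differentiating $\M[\phi]=0$ in $t$ shows that
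\[
\alpha=\alpha_E=\frac{\p_tf}{|\nH f|},\qquad\text{where locally }E=\{f<0\},
\]
is a Jacobi field. We write $\xi_r=r\,\xi\circ\delta_r$. This is a Jacobi field of $E_r$, and $\alpha_{E_r}=(\alpha_E)_r$.

The next proof adapts the arguments of \cite{Bo,SW}.

\begin{lemma}\label{smp}
Let $E$ and $F$ be minimizers near $p\in\p E\cap\Reg(F)$. If $E\subset F$ or $E\supset F$ near $p$, then $E=F$ near $p$.
\end{lemma}

\begin{proof}
We may assume that $E\subset F=\{x<\phi\}$ over a small connected open set $O\subset\W$.

{\em Step 1.} We show that the closed set $K=\{w\in O:(w,\phi(w))\in\p E\}$ is all of $O$. Otherwise, by Bony's propagation theorem \cite{Bo} and H\"ormander's condition, there is a closed Euclidean ball, of centre $w_1$ and radius $r$, that meets $K$ only at one point $w_0$ of its boundary, with $\nabla^\phi|w-w_1|^2\neq0$ at $w_0$.

Let $h=e^{-\la|w-w_1|^2}-e^{-\la r^2}$. For large $\la$ we have $\mathcal L_\phi h(w_0)>0$. Choose a closed ball $U$ centred at $w_0$ so small that $\mathcal L_\phi(h-c)>0$ on $U$ for $0\leq c\leq\max_Uh$. The compact set $\p U\cap\{h\geq0\}$ misses $K$. So, for small $\e>0$, the set $\overline E$ lies strictly below the graph of $\phi-\e h$ over $\p U$. Since $w_0\in K$, there is $c\in[0,\max_Uh]$ such that $\phi-\e(h-c)$ touches $E$ from above over an interior point of $U$. But $\M[\phi-\e(h-c)]<0$ for small $\e$, contrary to Lemma \ref{touch}.

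{\em Step 2.} Now $\p F\subset\p E$ near $p$. So $\Haus^m$-a.e.~point of $\p F$ belongs to $\Reg(E)$, and $E=F$ near such points. With $G=F\setminus\overline E$, it follows that $\mu_E=\mu_F+\mu_G$. If $G'$ is a competitor for $G$, then $\chi_F-\chi_{G'}$ is a competitor for $\chi_E$. Hence $G$ is a minimizer near $p$. If $p\in\p G$, Step 1 applied to $G$ gives $\p F\subset\p G$ near $p$. This is absurd, as $G$ is empty near almost every point of $\p F$. Thus $G$ is empty near $p$.
\end{proof}

\section{Vertical translations}\label{three}

\subsection{The deficit of a pair of sets}

Let $E$ and $F$ have finite $H$-perimeter in an open set $U$. Their \emph{deficit} is
\[
\df(E,F;U)=\sup\big\{\mu_E(U)+\mu_F(U)-|D_Hg_1|(U)-|D_Hg_2|(U)\big\}.
\]
The supremum is over the functions $g_1,g_2:U\to[0,1]$ that agree with $\chi_{E\cup F}$ and $\chi_{E\cap F}$, respectively, outside a compact subset of $U$. Recall that
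\begin{equation}\label{submod}
\mu_{E\cup F}+\mu_{E\cap F}\leq\mu_E+\mu_F .
\end{equation}
Hence $\df\geq0$, and $\sum_i\df(E,F;U_i)\leq\df(E,F;U)$ for disjoint open sets $U_i\subset U$.

\begin{lemma}\label{def}
\begin{itemize}
\item[i)] $\df(E,F;U)$ is lower semicontinuous under convergence of $E$ and $F$ in $L^1(U)$.
\item[ii)] If $E$ and $F$ are minimizers in $B_{R+h}$, then
\[
\df(E,F;B_R)\leq\frac Ch\,|(F\setminus E)\cap B_{R+h}| .
\]
\item[iii)] If $E$ is a minimizer in $\Omega$ and $U\Subset\Omega$, then $\df(E,E^s;U)\leq Cs^2$ for small $s$, where $C$ depends on $U$ and $\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
For a cut-off function $\zeta$ we use the inequality
\[
|D_H(\zeta g+(1-\zeta)g')|\leq\zeta|D_Hg|+(1-\zeta)|D_Hg'|+|\nH\zeta||g-g'| .
\]
Given admissible $g_1,g_2$ for $E,F$, let $\la=\mu_E+\mu_F-|D_Hg_1|-|D_Hg_2|$.

i) Let $E_j\to E$ and $F_j\to F$. Take $\zeta\in C_c^\infty(U)$ equal to $1$ wherever $g_1\neq\chi_{E\cup F}$ or $g_2\neq\chi_{E\cap F}$. Use $\zeta$ to glue $g_1,g_2$ to $\chi_{E_j\cup F_j},\chi_{E_j\cap F_j}$. By \eqref{submod} and the lower semicontinuity of perimeter, $\liminf_j\df(E_j,F_j;U)\geq\int\zeta\,d\la$. Now let $\zeta\uparrow1$.

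ii) Extend $g_1,g_2$ by $\chi_{E\cup F},\chi_{E\cap F}$ outside $B_R$, where then $\la\geq0$. Let $\zeta\in C_c^\infty(B_{R+h})$ be $1$ on $B_R$, with $|\nH\zeta|\leq C/h$. Compare $\chi_E$ with $\zeta g_1+(1-\zeta)\chi_E$, and $\chi_F$ with $\zeta g_2+(1-\zeta)\chi_F$. Outside $B_R$ we have $|g_1-\chi_E|=|g_2-\chi_F|=\chi_{F\setminus E}$. Adding the two inequalities gives $\la(B_R)\leq\int\zeta\,d\la\leq2\int_{F\setminus E}|\nH\zeta|$.

iii) Choose an open set $U'$ with $U\Subset U'\Subset\Omega$. A test function that is constant near $\overline U$ generates a contact vector field with compact support in $U'$, which we can normalize to be $-\p_t$ near $\overline U$. Let $\Phi_s$ be its flow. Since $\Phi_s$ preserves $H$,
\[
P(s):=\mu_{\Phi_s(E)}(U')=\int_{U'}|\det d\Phi_s|\,\big|(d\Phi_s|_H)^{-\mathsf T}\nu_E\big|\,d\mu_E .
\]
By (A1), $|P''|\leq C$ near $0$. By minimality, $P'(0)=0$. So $P(s)\leq P(0)+Cs^2$.

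For small $s$ we have $\Phi_s(E)=E^s$ near $\overline U$. Extend $g_1,g_2$ outside $U$ by the characteristic functions of $E\cup\Phi_s(E)$ and $E\cap\Phi_s(E)$. Both extensions are competitors for $\chi_E$ in $U'$. By \eqref{submod} on $U'\setminus U$, we get $2P(0)\leq P(0)+P(s)-\la(U)$.
\end{proof}

We shall use the scale invariant quantity
\[
\D(E,p,r)=\frac1{r^m}\int_0^{r^2}\df\big(E,E^s;B_r(p)\big)\frac{ds}s .
\]
The integrand is measurable by Lemma \ref{def} i).

\subsection{Minimizers with zero deficit}

We write $\df(E,F)=0$ if $\df(E,F;U)=0$ for all bounded $U$.

\begin{lemma}\label{zero}
Let $E,F$ be entire minimizers with $\df(E,F)=0$.
\begin{itemize}
\item[i)] If $p\in\Reg(E)\cap\p F$, then $E=F$ near $p$.
\item[ii)] If $E$ and $F$ are vertical, then $E\subset F$ or $F\subset E$.
\end{itemize}
\end{lemma}

\begin{proof}
Equality holds in \eqref{submod}, and $E\cup F$ and $E\cap F$ are minimizers. So every $p\in\p E$ lies on $\p G$, where $G$ is $E\cup F$ or $E\cap F$. In case i), Lemma \ref{smp} gives $E=G$ near $p$. Thus $E$ and $F$ are nested near $p$, and Lemma \ref{smp} applies again. In case ii), (A5) gives $E=G$, unless $\p E$ is empty, in which case there is nothing to prove.
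\end{proof}

\begin{proposition}\label{class}
Let $F$ be an entire minimizer.
\begin{itemize}
\item[i)] If $\df(F,F^s)=0$ for all $s$, then $F$ is monotone.
\item[ii)] If $F$ is decreasing and not vertical, then $\alpha>0$ on $\Reg(F)$. A vertical line through a point of $\Reg(F)$ contains no other point of $\p F$.
\end{itemize}
\end{proposition}

\begin{proof}
In case ii) we also have $\df(F,F^s)=0$, by Lemma \ref{def} ii).

{\em Step 1.} Let $p\in\Reg(F)$ and $I=\{s:\tau_sp\in\p F\}$. By Lemma \ref{zero}, $F^s=F$ near $p$ for each $s\in I$. If $\alpha(p)\neq0$, all the points of $I$ are transversal crossings with the same orientation. Two of them cannot be consecutive, so $I=\{0\}$. If $\alpha$ vanishes near $p$, then $I$ is open and closed, so $I=\R$.

{\em Step 2.} Suppose that a vertical line contains points at heights $t_1<t_2<t_3$ that lie alternately in $F$ and outside $\overline F$. The same is true for all $z$ in some open set $O\subset\R^{2n}$. The cylinder $O\times(t_1,t_2)$ meets $\p F$, and hence $\Reg(F)$. At each point of $\Reg(F)$ in this cylinder we have $I\neq\{0\}$, so $\alpha=0$. But then $I=\R$, a contradiction.

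Since $|\p F|=0$, it follows that $\chi_F$ is monotone on almost every vertical line. So the limits $F^{\pm\infty}=\lim_{s\to\pm\infty}F^s$ exist, and they are vertical minimizers. We have $\df(F^s,F^{-s})=0$ for all $s$, hence $\df(F^{+\infty},F^{-\infty})=0$ by Lemma \ref{def} i). By Lemma \ref{zero} the two limits are nested. Thus $\chi_F$ is monotone in the same direction on almost all lines, which proves i).

{\em Step 3.} In case ii) we have $\alpha\geq0$. If $\alpha(p)=0$, then $\alpha$ vanishes near $p$ by (A4), and $I=\R$. By (A2), $p\in\p F^{+\infty}\cap\p F^{-\infty}$. Since $F^{+\infty}\subset F\subset F^{-\infty}$, (A5) implies that $F$ is vertical, a contradiction. So $\alpha>0$, and Step 1 gives the last claim.
\end{proof}

\begin{corollary}\label{lim}
Let $E_j$ be minimizers in $B_{R_j}$, with $R_j\to\infty$ and $E_j\to F$. If $\D(E_j,0,R)\to0$ for every $R$, then $F$ is monotone.
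\end{corollary}

\begin{proof}
By Fatou's lemma and Lemma \ref{def} i), $\df(F,F^s)=0$ for a.e.~$s>0$. By semicontinuity and symmetry this holds for all $s$.
\end{proof}

\subsection{Blow-ups of monotone minimizers}

We need to measure how far a minimizer is from being vertical. Let $E$ be a minimizer in $B_3$. For $q\in\p E\cap B_1$, set
\[
\omega_E(q)=(1-\|q\|)\max_{\sigma\leq r\leq1}\big(\beta_0-\beta(E,q,r)\big)_+,
\]
and let $\omega_E=0$ elsewhere. Here $\sigma=\sigma(n)>0$ is chosen so that $\max\omega_F\geq c(n)>0$ for all entire minimizers $F$ with $0\in\p F$. This is possible by (A2), because $\Reg(F)$ is dense in $\p F$. The weight $\omega_E(q)$ is continuous in $(E,q)$. By Theorem \ref{flat}, its support is a compact subset of $\Reg(E)$, near which $\p E$ has uniformly bounded derivatives. For a Jacobi field $\xi$, let
\[
\Theta(E,\xi)=\max_{\p E}\,\omega_E\,\xi,\qquad\Theta(E)=\Theta(E,\alpha_E).
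\]
By smooth convergence, $\Theta(E)$ is continuous under convergence of minimizers. Let $F$ be an entire monotone minimizer with $0\in\p F$. By Proposition \ref{class}, $\Theta(F)>0$ if and only if $F$ is decreasing and not vertical.

\begin{proposition}\label{repel}
There is $\eta_0=\eta_0(n)>0$ with the following property. If $F$ is an entire minimizer that is decreasing and not vertical, and $p\in\p F\setminus\Reg(F)$, then
\[
\limsup_{r\to0}\Theta(F_{p,r})\geq\eta_0 .
\]
\end{proposition}

\begin{proof}
We begin with a compactness remark. Let $F_j\to F$ be entire minimizers with $0\in\p F_j$ and $F$ vertical. Let $\xi^j$ be positive Jacobi fields of $F_j$ with $\Theta(F_j,\xi^j)=1$. Then $\xi^j\geq c$ at one point of $\spt\omega_{F_j}$, and $\xi^j\leq C$ at another. The set $\Reg(F)$ is connected by (A5). By (A4), a subsequence of $\xi^j$ converges on compact subsets of $\Reg(F)$ to a positive Jacobi field $\xi$. Moreover $\Theta((F_j)_r,\xi^j_r)\to\Theta(F_r,\xi_r)$ for each $r$.

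Suppose that the proposition fails. After translating and dilating, we find decreasing entire minimizers $F_j$ with $0\in\p F_j\setminus\Reg(F_j)$ and $0<\Theta((F_j)_r)\leq1/j$ for all $r\leq1$. Let $\kappa=1/(6n)$. Dilate again, by the value of $r\in(0,1]$ that maximizes $r^\kappa\Theta((F_j)_r)$. We then have
\[
\Theta((F_j)_r)\leq r^{-\kappa}\Theta(F_j)\qquad\text{for }r\leq1 .
\]
A subsequence converges to a decreasing minimizer $F$ with $\Theta(F)=0$. So $F$ is vertical, and $0\in\p F\setminus\Reg(F)$. For $n\leq3$ this already contradicts (A5).

Let $n\geq4$. The remark, applied to $\alpha_{F_j}/\Theta(F_j)$, gives a positive Jacobi field $\xi$ of $F$ with $\Theta(F_r,\xi_r)\leq r^{-\kappa}$ for $r\leq1$. Let $r_i$ maximize $r^{2\kappa}\Theta(F_r,\xi_r)$ over $(0,1/i]$. By (A5), a subsequence of $F_{r_i}$ converges to the cylinder $G$ over a singular minimizing cone. The remark now gives a positive Jacobi field $\xi'$ of $G$ with
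\[
\Theta(G,\xi'_r)\leq r^{-2\kappa}\qquad\text{for }r\leq1 .
\]
On the other hand, Lemma \ref{cone} and (A4) give $\Theta(G,\xi'_r)\geq c\,r^{-1/(2n-1)}$ for small $r$. Since $2\kappa<1/(2n-1)$, this is a contradiction.
\end{proof}

\begin{corollary}\label{strict}
Let $F$ be an entire minimizer that is decreasing and not vertical. Then every vertical line contains at most one point of $\p F$.
\end{corollary}

\begin{proof}
Otherwise, by monotonicity, $\p F$ contains a vertical segment $S$. By Proposition \ref{class}, $S$ misses $\Reg(F)$. Let $S_j$ be the set of $q\in S$ such that $\Theta(F_{q,r})>\eta_0/2$ for some $r\in[2^{-j-1},2^{-j}]$.

If $q\in S_j$, the uniform bounds near the support of the weight show that the projection of $\Reg(F)\cap B_{2^{1-j}}(q)$ to $\R^{2n}$ has measure at least $c\,2^{-2nj}$. By Proposition \ref{class}, disjoint balls give disjoint projections. All these projections lie in one Euclidean ball of radius $2^{1-j}$. So there are at most $C$ disjoint balls $B_{2^{1-j}}(q)$ with $q\in S_j$, and $S_j$ has Euclidean length at most $C4^{-j}$. Hence almost every $q\in S$ belongs to finitely many $S_j$. This contradicts Proposition \ref{repel}.
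\end{proof}

\section{Euclidean regularity}\label{four}

\subsection{Proof of Theorem \ref{char}}

The next lemma shows that, as long as the deficit is small, a lower bound on $\Theta$ passes to smaller scales.

\begin{lemma}\label{step}
For each $\eta\in(0,\eta_0)$ there are $L\geq3$ and $\e,\vartheta\in(0,1/2)$ with the following property. Let $E$ be a minimizer in $B_{3L}$ with $0\in\p E$, $\Theta(E)\geq\eta$, and $\D(E,0,L)\leq\e$. Then one of the following holds.
\begin{itemize}
\item[a)] We have $0\in\Reg(E)$, and $E$ coincides in $\{|z|<\vartheta,\ |t|\leq1\}$ with $\{t<u(z)\}$, where $|u|<1$ and $\|u\|_{C^2}\leq1/\vartheta$.
\item[b)] There is $r\in[\vartheta,1/2]$ such that $\Theta(E_r)\geq\eta$ and
\[
(z,t)\notin\overline E,\quad(z,-t)\in E\qquad\text{for }|z|<\vartheta,\ r^2\leq t\leq1 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that the statement fails for a set $E_j$ with $L=j$, $\e=j^{-m-1}$ and $\vartheta=1/j$. A subsequence converges to an entire minimizer $F$, which is monotone by Corollary \ref{lim}. As $\Theta(F)\geq\eta$, the set $F$ is decreasing and not vertical. By Corollary \ref{strict}, the positive $t$-axis lies outside $\overline F$ and the negative one lies in $F$.

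If $0\in\Reg(F)$, then $\alpha_F(0)>0$. By smooth convergence near $0$ and by (A2), a) holds for $E_j$ when $j$ is large. If $0\notin\Reg(F)$, Proposition \ref{repel} gives $r\leq1/2$ with $\Theta(F_r)>\eta$. By the continuity of $\Theta$ and by (A2), b) holds for $E_j$ when $j$ is large. Both cases are contradictory.
\end{proof}

\begin{proof}[Proof of Theorem \ref{char}]
By (A2), $F$ is an entire minimizer. Passing to complements, we may assume that it is decreasing. Fix $\eta\in(0,\eta_0)$ smaller than the minimum of $\Theta(F_{q,1})$ over $q\in\p F\cap\overline B_1$. Let $L,\e,\vartheta$ be given by Lemma \ref{step}. The constants below may depend on them. We write $E=E_j$ with $j$ large, so that $\Theta(E_{q,1})\geq\eta$ for all $q\in\p E\cap B_1$.

{\em Step 1: a stopping radius.} For $q\in\p E\cap B_1$ we define radii $1=r_0>r_1>\cdots$ with $\Theta(E_{q,r_i})\geq\eta$, and a number $\varrho(q)\geq0$. If $\D(E,q,Lr_i)>\e$, we stop and set $\varrho(q)=r_i$. Otherwise we apply Lemma \ref{step} to $E_{q,r_i}$. In case a) we stop and set $\varrho(q)=0$. In case b) we set $r_{i+1}=rr_i$ and continue. If the process never stops, we set $\varrho(q)=0$. By construction,
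\begin{equation}\label{axis}
\tau_sq\notin\overline E\quad\text{and}\quad\tau_{-s}q\in E\qquad\text{for }\varrho(q)^2<s\leq1 .
\end{equation}

The set $E^s\setminus E$ lies within distance $\sqrt s$ of $\p E$. So (A1) gives
\begin{equation}\label{tube}
|(E^s\setminus E)\cap B_r(q)|\leq C\sqrt s\,r^m\qquad\text{for }s\leq r^2 .
\end{equation}
By Lemma \ref{def} ii),
\[
\e\,\varrho(q)^m\leq C\int_0^{L^2}|(E^s\setminus E)\cap B_{L+2}|\,\frac{ds}s .
\]
Since $F^s\subset F$, the right hand side tends to $0$ as $j\to\infty$, by \eqref{tube} and dominated convergence. Hence $\sup\varrho\to0$.

{\em Step 2: $\varrho=0$ on $\p E\cap B_{1/2}$ for large $j$.} Let $M$ be a large constant, to be fixed independently of $j$. Suppose that $\varrho(q)>0$ for some $q\in B_{1/2}$. As long as there is $q'\in B_{M\varrho(q)}(q)$ with $\varrho(q')>2\varrho(q)$, replace $q$ by $q'$. This ends after finitely many steps. The total displacement is at most $2M\sup\varrho$, which is less than $1/4$ for large $j$. Translate the final point to $0$ and dilate its stopping radius to $1$. In these coordinates,
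\[
\varrho(0)=1,\qquad\varrho\leq2\quad\text{on }\p E\cap B_M,
\]
and \eqref{axis} holds for $\varrho(q)^2<s\leq4L^2$. Define
\[
G(R)=\int_0^{4L^2}\df(E,E^s;B_R)\frac{ds}s,\qquad
V(R)=\int_0^{4L^2}|(E^s\setminus E)\cap B_R|\frac{ds}s .
\]
We have $G(L)\geq\e$. Lemma \ref{def} ii) and \eqref{tube} give
\begin{equation}\label{GV}
G(R)\leq\frac ChV(R+h),\qquad G(M)\leq CM^m .
\end{equation}
We claim the reverse inequality
\begin{equation}\label{VG}
V(R)\leq CG(R+4L)\qquad\text{for }R+4L\leq M .
\end{equation}

Let $s\leq4L^2$ and $p\in(E^s\setminus\overline E)\cap B_R$. The segment from $p$ to $\tau_sp$ contains a point $q\in\p E\cap B_{R+2L}$. Since $p\notin\overline E$ and $\tau_sp\in E$, \eqref{axis} forces $s\leq2\varrho(q)^2$.

Apply Vitali's covering lemma to the balls $B_{L\varrho(q)}(q)$ with $q\in\p E\cap B_{R+2L}$ and $\varrho(q)>0$. We get disjoint balls $B_{L\varrho_i}(q_i)\subset B_{R+4L}$, where $\varrho_i=\varrho(q_i)$, such that each ball of the family meets one of them with $\varrho_i\geq\varrho(q)/2$. So the point $p$ above lies in $B_{6L\varrho_i}(q_i)$ for some $i$ with $s\leq8\varrho_i^2$. By \eqref{tube},
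\[
V(R)\leq C\sum_i\varrho_i^m\int_0^{8\varrho_i^2}\frac{ds}{\sqrt s}\leq C\sum_i\varrho_i^m .
\]
On the other hand, $\D(E,q_i,L\varrho_i)>\e$ and $\varrho_i\leq2$. By the superadditivity of the deficit, $\e\sum_i\varrho_i^m\leq G(R+4L)$. This proves \eqref{VG}.

By \eqref{GV} and \eqref{VG} with $h$ large, there is a constant $h'$, independent of $M$, such that $G(R)\leq\frac12G(R+h')$ whenever $R+h'\leq M$. Iterating,
\[
\e\leq G(L)\leq2^{1-(M-L)/h'}CM^m .
\]
This is false for $M$ large, and Step 2 is complete.

{\em Step 3: the $C^{1,1}$ estimate.} We return to the original coordinates. Let $q\in\p E\cap B_{1/2}$. If the process at $q$ is infinite, set $r_*=0$ and $\ell_q=0$. Otherwise it ends with case a) at a radius $r_*$, and $q\in\Reg(E)$. In this case, let $t=\ell_q(z)$ be the tangent plane to $q^{-1}\ast\p E$ at $0$. Then $|\ell_q(z)|\leq Cr_*|z|$. We claim that
\begin{equation}\label{quad}
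|t-\ell_q(z)|\leq C|z|^2\qquad\text{for }(z,t)\in q^{-1}\ast\p E,\ |t|\leq1 .
\end{equation}
If $r_{i+1}^2\leq|t|\leq r_i^2$ for some $i$, then b) gives $|z|\geq\vartheta r_i$. Thus $|t|+|\ell_q(z)|\leq C|z|^2$. The same holds if $|t|\leq r_*^2$ and $|z|\geq\vartheta r_*$. If $|t|\leq r_*^2$ and $|z|<\vartheta r_*$, then \eqref{quad} follows from a), because second derivatives of a graph $t=u(z)$ are invariant under dilations.

Now take $q=0$. Every segment $\{z\}\times[-1,1]$ with $|z|<\vartheta$ meets $\p E$. By \eqref{quad}, the intersection lies in $B_{1/4}$ if $|z|<c$, and by \eqref{axis} it is a single point. So $\p E$ is a graph $t=u(z)$ in $U=\{|z|<c,\ |t|<1\}$.

Left translations change such a graph by a translation in $z$ and an affine function. Hence \eqref{quad} says that at every point $u$ has an affine approximation with error at most $C|z'-z|^2$. After reducing $c$, it follows that $\|u\|_{C^{1,1}}\leq C$. Finally, if $q\notin\Reg(E)$, then $\ell_q=0$, which means that $q$ is characteristic.
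\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
Call a point of $\p E\cap\Omega$ \emph{good} if it has a neighbourhood in which $\p E$ is a $C^{1,1}$ hypersurface whose non-characteristic points all belong to $\Reg(E)$. Let $\Sigma=\Sigma(E)$ be the set of the other points of $\p E\cap\Omega$. It is relatively closed, and i) holds by definition.

{\em Step 1.} Let $K\subset\Omega$ be compact, and let $B_r(q_i)$ be disjoint balls with $q_i\in K$ and $r$ small. By superadditivity and Lemma \ref{def} iii),
\begin{equation}\label{pack}
\sum_i\D(E,q_i,r)\leq\frac C{r^m}\int_0^{r^2}s\,ds\leq Cr^{4-m}.
\end{equation}
So, for $\e>0$, the set $\{q\in K:\D(E,q,2^{-j})>\e\}$ is covered by $C\e^{-1}2^{j(m-4)}$ balls of radius $2^{1-j}$. Fix $d>m-4$. Summing over $j$, and using $\D(E,q,r')\leq2^m\D(E,q,r)$ for $r/2\leq r'\leq r$, we find
\begin{equation}\label{van}
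\lim_{r\to0}\D(E,q,r)=0\qquad\text{for $\Haus^d$-a.e.~}q\in\Omega .
\end{equation}

{\em Step 2.} We conclude by the density argument of Federer \cite{Fe}. Suppose that $\Haus^d(\Sigma)>0$, and let $\Haus^d_\infty$ be the Hausdorff content. By \cite[Theorem 3.6]{Si1}, there are a point $q\in\Sigma$ satisfying \eqref{van} and radii $r_j\to0$ such that
\[
\Haus^d_\infty\big(\Sigma(E_{q,r_j})\cap\overline B_1\big)\geq c>0 .
\]
A subsequence of $E_{q,r_j}$ converges to an entire minimizer $F$, which is monotone by Corollary \ref{lim}. If $F$ were not vertical, $q$ would be good by Theorem \ref{char}. So $F$ is vertical.

By smooth convergence near $\Reg(F)$, the sets $\Sigma(E_{q,r_j})\cap\overline B_1$ eventually lie in any given neighbourhood of the compact set $(\p F\setminus\Reg(F))\cap\overline B_1$. This set therefore has positive $\Haus^d$ measure. But its dimension is at most $2n-6<d$, by (A5). This proves ii).

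{\em Step 3.} Let $n\leq3$. We claim that there is $\e>0$ such that $\D(E,q,r)\geq\e$ whenever $q\in\Sigma$ and $B_{3r}(q)\subset\Omega$. Otherwise there are $q_j\in\Sigma$ and $r_j$ with $\D(E,q_j,r_j)\leq j^{-m-1}$. A subsequence of $E_{q_j,r_j/j}$ converges to a monotone entire minimizer $F$, by Corollary \ref{lim}. If $F$ is not vertical, $q_j$ is good for large $j$ by Theorem \ref{char}. If $F$ is vertical, then $0\in\Reg(F)$ by (A5), and $q_j$ is good again. This proves the claim. By \eqref{pack}, $\Sigma\cap K$ is covered by $Cr^{4-m}$ balls of radius $2r$, for every small $r$. This proves iii).
\end{proof}

\section{Appendix A}

We state the known results used above. For (A1)--(A3) see \cite[Appendix A]{MV} and \cite{FSSC2}.

\medskip\noindent
(A1) If $E$ is a minimizer in $B_{2r}(p)$ and $p\in\p E$, then $|B_r(p)\cap E|$ and $|B_r(p)\setminus E|$ are at least $cr^{m+1}$, and $cr^m\leq\mu_E(B_r(p))\leq Cr^m$. Consequently $\mu_E$ is comparable to $\Haus^m$ on $\p E$. Also, the $\sigma$-neighbourhood of $\p E$ has measure at most $C\sigma r^m$ in any ball of radius $r\geq\sigma$ well inside the domain.

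\medskip\noindent
(A2) A sequence of minimizers in $\Omega$ has a subsequence converging to a minimizer. The boundaries converge in $\Omega$ in the sense of Kuratowski.

\medskip\noindent
(A3) At $\Haus^m$-a.e.~$p\in\p E$, the sets $E_{p,r}$ converge to a vertical half-space as $r\to0$.

\medskip\noindent
(A4) Nonnegative solutions of $\mathcal L_\phi v=0$ on a connected open set satisfy Harnack's inequality and interior $C^k$ estimates on compact subsets \cite{Bo}. The constants are uniform when $\phi$ ranges over a bounded subset of $C^\infty$. Indeed, $\mathcal L_\phi$ is in divergence form with respect to $\nabla^\phi$, with smooth lower order terms. So Moser's iteration \cite{CDG} applies, with doubling and Poincar\'e constants that are uniform by \cite{BBP}. The subelliptic estimates are uniform as well, since $\p_t$ is a multiple of the fixed bracket $[X_2,Y_2]$.

\medskip\noindent
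(A5) Let $F=F_0\times\R$ be a vertical entire minimizer. Then $F_0$ minimizes the Euclidean perimeter in $\R^{2n}$, as one sees by modifying $F$ for $|t|<h$ and letting $h\to\infty$. We have $\Reg(F)=\reg\p F_0\times\R$, and the Euclidean theory gives the following facts.
\begin{itemize}
\item[--] $\Reg(F)$ is connected \cite{BG}.
\item[--] $\p F\setminus\Reg(F)$ is empty for $n\leq3$. In general its dimension is at most $(2n-8)+2$, by \cite{Fe}.
\item[--] Every blow-up of $F$ at a point of $\p F\setminus\Reg(F)$ is the cylinder over a minimizing cone that is singular at $0$, see \cite{Si1}.
\item[--] Two nested vertical entire minimizers with a common boundary point coincide \cite{BG,Si2}.
\end{itemize}

\section{Appendix B}

We prove the growth estimate used in Proposition \ref{repel}. Let $\Gamma\subset\R^{2n}$ be the boundary of a minimizing cone that is singular at $0$. It has dimension $\ell=2n-1\geq7$. We denote its second fundamental form by $\mathrm{II}$.

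\begin{lemma}\label{cone}
Let $\xi$ be a positive Jacobi field on $\reg\Gamma\times\R$. Then there are $z_0\in\reg\Gamma$ and $c>0$ such that $\xi(rz_0,0)\geq c\,r^{-1-1/\ell}$ for all small $r$.
\end{lemma}

\begin{proof}
{\em Step 1.} Let $d(z)$ be the signed distance from $\Gamma$. Near $\reg\Gamma$ we have $\Delta d=-|\mathrm{II}|^2d+O(d^2)$. Linearizing the mean curvature of $\{d=\e\xi\}$, we find that the Jacobi equation is
\[
L\xi:=\dive^\top\nabla^\top\xi+|\mathrm{II}|^2\xi=0 .
\]
Here $\nabla^\top$ is the tangential part of $\nH$, and $\dive^\top$ is the tangential horizontal divergence. On functions of $z$, $L$ is the Euclidean Jacobi operator. Let $r=|z|$. Since $\nH t=2(y,-x)$ and $\Gamma$ is minimal,
\begin{equation}\label{tt}
|\nabla^\top t|\leq2r,\qquad\langle\nabla^\top t,\nabla^\top r\rangle=0,\qquad\dive^\top\nabla^\top t=0 .
\end{equation}

{\em Step 2.} Let $S=\reg\Gamma\cap\{r=1\}$ and $L_S=\Delta_S+|\mathrm{II}|^2$. For a function $\psi$ on $S$, extended with degree $0$,
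\[
L(r^{-\gamma}\psi)=r^{-\gamma-2}\big(L_S\psi-q(\gamma)\psi\big),\qquad q(\gamma)=\gamma(\ell-2-\gamma).
\]
Take $\gamma=1+1/\ell$ and $\gamma'=1+2/\ell$. Then $q(\gamma)<q(\gamma')<\ell-1$.

By Zhu's extension \cite{Z} of Simons' estimate, the infimum of the Rayleigh quotient of $-L_S$ on $C_c^\infty(S)$ is at most $-(\ell-1)$. So there is a smooth domain $O\Subset S$ whose first Dirichlet eigenfunction $\psi_1>0$ satisfies $L_S\psi_1=\la\psi_1$ with $\la>q(\gamma')$. By Hopf's lemma, for small $\e>0$ the function $\psi=\psi_1+\e\psi_1^2$ satisfies $L_S\psi-q(\gamma')\psi\geq c>0$ on $\overline O$. For $\sigma>0$, let $\zeta=r^{-\gamma}-\sigma r^{-\gamma'}$. Over $O$, wherever $\zeta>0$, we get
\[
L(\zeta\psi)=\frac{\zeta}{r^2}\big(L_S\psi-q(\gamma')\psi\big)+\big(q(\gamma')-q(\gamma)\big)r^{-\gamma-2}\psi\geq\frac{c\,\zeta}{r^2}.
\]

{\em Step 3.} The equation is invariant under dilations and vertical translations. Apply Harnack's inequality along a ray up to the radius $1+|t|^{1/2}$, then vertically, and then back along the ray. This gives $K>0$ such that $\xi(z,t)\geq c(1+|t|)^{-K}$ for $z$ in a compact subset of the cone over $\overline O$ not containing $0$, with $c$ depending on the subset. Let $\chi(t)=(1+t^2)^{-K}$. By \eqref{tt}, wherever $\zeta>0$,
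\[
L(\zeta\psi\chi)\geq\zeta\chi\,(cr^{-2}-C-Cr^2).
\]
This is positive for $r\leq r_1$, with $r_1>0$ independent of $\sigma$.

Consider the ratio $\zeta\psi\chi/\xi$ on $\{\zeta>0,\ r<r_1,\ z/r\in O\}$. It has no interior maximum, because $L\xi=0$. It vanishes where $\zeta\psi=0$, and it tends to $0$ as $|t|\to\infty$. On $\{r=r_1\}$ it is bounded independently of $\sigma$. Letting $\sigma\to0$, we obtain $\xi\geq c\,r^{-\gamma}\psi\chi$ for $r\leq r_1$. Any $z_0\in O$ satisfies the claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} E. Bombieri and E. Giusti, Harnack's inequality for elliptic differential equations on minimal surfaces, \emph{Invent. Math.} 15 (1972), 24--46.

\bibitem{Bo} J.-M. Bony, Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es, \emph{Ann. Inst. Fourier} 19 (1969), 277--304.

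\bibitem{BBP} M. Bramanti, L. Brandolini and M. Pedroni, Basic properties of nonsmooth H\"ormander's vector fields and Poincar\'e's inequality, \emph{Forum Math.} 25 (2013), 703--769.

\bibitem{Ca} L. Caffarelli, A Harnack inequality approach to the regularity of free boundaries. II, \emph{Comm. Pure Appl. Math.} 42 (1989), 55--78.

\bibitem{CCM} L. Capogna, G. Citti and M. Manfredini, Smoothness of Lipschitz minimal intrinsic graphs in Heisenberg groups $\mathbb H^n$, $n>1$, \emph{J. Reine Angew. Math.} 648 (2010), 75--110.

\bibitem{CDG} L. Capogna, D. Danielli and N. Garofalo, An embedding theorem and the Harnack inequality for nonlinear subelliptic equations, \emph{Comm. Partial Differential Equations} 18 (1993), 1765--1794.

\bibitem{CHMY} J.-H. Cheng, J.-F. Hwang, A. Malchiodi and P. Yang, Minimal surfaces in pseudohermitian geometry, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 4 (2005), 129--177.

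\bibitem{CHY} J.-H. Cheng, J.-F. Hwang and P. Yang, Existence and uniqueness for $p$-area minimizers in the Heisenberg group, \emph{Math. Ann.} 337 (2007), 253--293.

\bibitem{CMS} O. Chodosh, C. Mantoulidis and F. Schulze, Generic regularity for minimizing hypersurfaces in dimensions 9 and 10, arXiv:2302.02253.

\bibitem{CSV} E. Cinti, J. Serra and E. Valdinoci, Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces, \emph{J. Differential Geom.} 112 (2019), 447--504.

\bibitem{Fe} H. Federer, The singular sets of area minimizing rectifiable currents with codimension one and of area minimizing flat chains modulo two with arbitrary codimension, \emph{Bull. Amer. Math. Soc.} 76 (1970), 767--771.

\bibitem{FSSC1} B. Franchi, R. Serapioni and F. Serra Cassano, Meyers--Serrin type theorems and relaxation of variational integrals depending on vector fields, \emph{Houston J. Math.} 22 (1996), 859--890.

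\bibitem{FSSC2} B. Franchi, R. Serapioni and F. Serra Cassano, Rectifiability and perimeter in the Heisenberg group, \emph{Math. Ann.} 321 (2001), 479--531.

\bibitem{GN} N. Garofalo and D.-M. Nhieu, Isoperimetric and Sobolev inequalities for Carnot--Carath\'eodory spaces and the existence of minimal surfaces, \emph{Comm. Pure Appl. Math.} 49 (1996), 1081--1144.

\bibitem{M1} R. Monti, Lipschitz approximation of $\mathbb H$-perimeter minimizing boundaries, \emph{Calc. Var. Partial Differential Equations} 50 (2014), 171--198.

\bibitem{M2} R. Monti, Minimal surfaces and harmonic functions in the Heisenberg group, \emph{Nonlinear Anal.} 126 (2015), 378--393.

\bibitem{MM} R. Monti and D. Morbidelli, Regular domains in homogeneous groups, \emph{Trans. Amer. Math. Soc.} 357 (2005), 2975--3011.

\bibitem{MS} R. Monti and G. Stefani, Improved Lipschitz approximation of $H$-perimeter minimizing boundaries, \emph{J. Math. Pures Appl.} 108 (2017), 372--398.

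\bibitem{MV} R. Monti and D. Vittone, Height estimate and slicing formulas in the Heisenberg group, \emph{Anal. PDE} 8 (2015), 1421--1454.

\bibitem{PSTV} A. Pinamonti, F. Serra Cassano, G. Treu and D. Vittone, BV minimizers of the area functional in the Heisenberg group under the bounded slope condition, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 14 (2015), 907--935.

\bibitem{R} M. Ritor\'e, Examples of area-minimizing surfaces in the sub-Riemannian Heisenberg group $\mathbb H^1$ with low regularity, \emph{Calc. Var. Partial Differential Equations} 34 (2009), 179--192.

\bibitem{Sa} O. Savin, Small perturbation solutions for elliptic equations, \emph{Comm. Partial Differential Equations} 32 (2007), 557--578.

\bibitem{SV} O. Savin and E. Valdinoci, Regularity of nonlocal minimal cones in dimension 2, \emph{Calc. Var. Partial Differential Equations} 48 (2013), 33--39.

\bibitem{SCV} F. Serra Cassano and D. Vittone, Graphs of bounded variation, existence and local boundedness of non-parametric minimal surfaces in Heisenberg groups, \emph{Adv. Calc. Var.} 7 (2014), 409--492.

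\bibitem{Si1} L. Simon, \emph{Lectures on Geometric Measure Theory}, Australian National University, Canberra, 1983.

\bibitem{Si2} L. Simon, A strict maximum principle for area minimizing hypersurfaces, \emph{J. Differential Geom.} 26 (1987), 327--335.

\bibitem{Si3} L. Simon, A general asymptotic decay lemma for elliptic problems, in \emph{Handbook of Geometric Analysis, No.~1}, International Press, 2008.

\bibitem{SW} B. Solomon and B. White, A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals, \emph{Indiana Univ. Math. J.} 38 (1989), 683--691.

\bibitem{Y} Y. Yu, Blow-ups of minimal surfaces in the Heisenberg group, arXiv:2407.05513.

\bibitem{Z} J. J. Zhu, First stability eigenvalue of singular minimal hypersurfaces in spheres, \emph{Calc. Var. Partial Differential Equations} 57 (2018), Paper No.~130.

\end{thebibliography}

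\end{document}
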